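\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newenvironment{enuma}{\begin{enumerate}[{\rm(a) }]}{\end{enumerate}}
\newcommand{\calf}{\mathcal F}\newcommand{\cale}{\mathcal E}
\newcommand{\calk}{\mathcal K}\newcommand{\calh}{\mathcal H}
\newcommand{\calb}{\mathcal B}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Fr}{Fr}
\newcommand{\autf}{\Aut_{\calf}}\newcommand{\homf}{\Hom_{\calf}}
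\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\ }

\title{Simple fusion systems over infinite discrete $p$-toral groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, for every prime $p$, the simple fusion systems over infinite
discrete $p$-toral groups. Either such a system is that of a centerless
simple $p$-compact group from an explicit list, or $p$ is odd, the identity
component has index $p$, and the system is one of those found by Oliver and
Ruiz. This removes from their classification of infinite simple systems the
hypothesis that there be an abelian subgroup of index $p$. The proof rests on
a description, valid in every saturated fusion system, of the morphisms that
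do not extend over the identity component.
\end{abstract}

\maketitle

A \emph{discrete $p$-toral group} $S$ is an extension of a \emph{discrete
$p$-torus} $T\cong(\Z/p^\infty)^r$, its identity component, by a finite
$p$-group. Broto, Levi, and Oliver \cite{BLO3} carried Puig's \emph{saturated
fusion systems} over to these groups, and showed that each compact Lie group
and each $p$-compact group gives rise to one. A saturated fusion system is
\emph{simple} if its only normal subsystems are itself and the trivial one.

Connected $p$-compact groups are classified by their root data
\cite{AGMV,AG}, but fusion systems form a larger class. Gonz\'alez \cite{Go}
studied those of rank one, and Gonz\'alez, Lozano, and Ruiz \cite{GLR} found
simple systems over infinite groups that come from no $p$-compact group.
Building on \cite{Ol} and \cite{COS}, Oliver and Ruiz
\cite[Theorems 5.6, 5.12, and B]{OR} then determined all simple fusion systems
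over infinite discrete $p$-toral groups that have an abelian subgroup of index
$p$, and found many more such examples. The realizability of these was settled
in \cite{BLOr}. We know of no classification, in arbitrary rank, without the
hypothesis on the index.

Here we remove that hypothesis, for all primes. The two main results come at
the ends of Sections \ref{s:ext} and \ref{s:simple}. Theorem \ref{ThB} says
that a simple fusion system over an infinite discrete $p$-toral group is either
\begin{itemize}
\item one of the systems of Oliver and Ruiz, with $p$ odd and $|S/T|=p$; or
\item the fusion system of one of the $p$-compact groups in Table
\ref{tbl:list},
\end{itemize}
and that all of these are simple. Thus \cite{OR} already contains every
infinite simple system that does not come from a $p$-compact group. For $p=2$
there are only the systems of the centerless simple compact Lie groups and of
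$DI(4)$.

Theorem \ref{ThA} applies to all saturated fusion systems. It shows that such a
system is determined by the normalizer of $T$ together with certain subgroups
that we call \emph{roots}, each carrying the fusion of $SU(p)$ or $PSU(p)$, and
their orthogonal complements. The two types of roots correspond to the classes
$\calb$ and $\calh$ of \cite{OR}. Root subgroups play a similar part for
$2$-compact groups in \cite{DW2} and \cite{AG}, and we borrow from Tits
\cite{Ti} the argument for the braid relations. The study of two conjugates of
a quadratically acting subgroup, with which Section \ref{s:ess} begins, is a
standard device in the local theory of finite groups.

The classification of finite simple groups is needed only for $p\ge5$, in
Proposition \ref{p:linear} and in the list of modules in \cite{COS}. We prove
nothing new about fusion systems over finite $p$-groups.

We write $c_x(y)=xyx^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. The identity component
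of $P$ is $P^\circ$, and $\Fr(P)$ is the Frattini subgroup of a finite group
$P$. A \emph{torus} is a discrete $p$-torus.

\section{Background}\label{s:back}

Our terminology is that of \cite[\S\,1]{OR}. In particular, a saturated
subsystem is \emph{normal} if its underlying group is strongly closed and the
invariance, Frattini, and extension conditions of \cite[Definition 1.4]{OR}
hold.

\begin{Not}
Throughout, $\calf$ is a saturated fusion system over an infinite discrete
$p$-toral group $S$, and
\[ T=S^\circ,\quad C=C_S(T),\quad W=\autf(T),\quad
\Lambda=\Hom(\Z/p^\infty,T),\quad M=\Q_p\otimes\Lambda. \]
\end{Not}

The groups $P$ and $\autf(P)$ are locally finite, so the usual results on
coprime action apply. A subgroup of $\autf(P)$ that is trivial on the factors
of a finite normal series is a $p$-group, and $P<P'$ implies $P<N_{P'}(P)$
\cite[\S\,1]{BLO3}. We also use the following facts.

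\begin{Prop}\label{p:facts}
\begin{enuma}
\item If $P'$ is a fully normalized conjugate of $P$, then some morphism
$N_S(P)\to N_S(P')$ sends $P$ to $P'$. Normalizers of fully normalized
subgroups, centralizers of fully centralized subgroups, and quotients by weakly
closed subgroups are saturated \cite{BLO6,BLOr}.
\item Each morphism defined on $P$ extends to a subgroup $P^\bullet\ge P$,
and the groups $P^\bullet$ fall into finitely many $S$-conjugacy classes. Also,
$\calf$ is generated by the automorphisms of its centric radical subgroups
\cite[\S\,3]{BLO3}.
\item There is a group $N$, containing $S$ with finite index prime to $p$,
such that $C\trianglelefteq N$, $C_N(C)\le C$, and $\calf_S(N)=N_\calf(C)$
\cite{LL,Mo}, \cite[Proposition 1.21]{GL}.
\item If $\calf$ is the fusion system of a connected compact Lie group or
$p$-compact group, then $C=T$, $W$ is its Weyl group, and every element of $S$
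is $\calf$-conjugate into $T$ \cite{DW1}, \cite[\S\S\,9--10]{BLO3}.
\end{enuma}
\end{Prop}

Products of saturated systems are saturated, as in the finite case
\cite[Theorem I.6.6]{AKO}. Indeed, a subgroup with fully normalized projections
$P_1,P_2$ is receptive, and one of its conjugates under
$\Aut_{\calf_1}(P_1)\times\Aut_{\calf_2}(P_2)$ is fully automized.

\begin{Lem}[{cf.\ \cite[Lemma 2.4]{BLO3}}]\label{l:toral}
\begin{enuma}
\item If $X\le T$, then each $\varphi\in\homf(X,C)$ is the restriction of an
element of $W$. Fully centralized conjugates of $X$ lie in $T$.
\item If $X$ is conjugate into $T$ and $D\le C_T(X)$ is a torus, then some
$\varphi\in\homf(XD,T)$ is the identity on $D$.
\end{enuma}
\end{Lem}

\begin{proof}
Let $\psi$ send $\varphi(X)$ to a fully centralized subgroup. Both $\psi$ and
$\psi\varphi$ extend over $T$ and send $T$ onto itself, which gives (a). For
(b), send $X$ to a fully centralized conjugate, extend over $D$, and correct by
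an element of $W$.
\end{proof}

Call $u\in W$ \emph{small} if it has order $p$ and $T_u=[T,u]$ has rank $p-1$.
Set $D_u=C_T(u)^\circ$, so that $T=T_uD_u$. Then
$T_u\cong\Q_p(\zeta)/\Z_p[\zeta]$ for a primitive $p$-th root of unity $\zeta$
\cite[Lemma A.5]{OR}. So the proper $u$-invariant subgroups of $T_u$ form a
chain of groups $T_u^{(k)}$ of order $p^k$, with $[T_u^{(k+1)},u]=T_u^{(k)}$.
Also $C_T(u)=T_u^{(1)}D_u$, and each automorphism of $T_u$ of $p$-power order
commuting with $u$ is a power of $u$.

\begin{Lem}\label{l:small}
Let $u,u'\in W$ be small.
\begin{enuma}
\item $C_W(D_u)$ normalizes $T_u$, and has $\gen u$ as a Sylow $p$-subgroup. If
$T_u=T_{u'}$, then $D_u=D_{u'}$.
\item If $\gen{u,u'}$ is a $p$-group, then either $\gen u=\gen{u'}$; or
$T_u\le D_{u'}$ and $T_{u'}\le D_u$; or $p=2$ and $\gen{u,u'}$ is dihedral of
order $8$.
\end{enuma}
\end{Lem}

\begin{proof}
A finite $p$-subgroup of $GL_d(\Q_p)$ has order at most $p$ if $d<2(p-1)$, and
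is abelian if $d<p(p-1)$. With Maschke's theorem this gives (a). In (b), the
group acts faithfully on a space of dimension at most $2(p-1)$. So it is
abelian if $p$ is odd, and has order at most $8$ if $p=2$ since
$\sqrt2\notin\Q_2$. If $u'$ commutes with $u$ and is nontrivial on $T_u$, then
$T_{u'}=T_u$.
\end{proof}

\section{Essential subgroups that do not contain the identity component}
\label{s:ess}

When $Q$ is a $p$-group with $Q/\Fr(Q)\cong C_p^2$, let $A(Q)$ be the group of
automorphisms that have determinant $1$ on $Q/\Fr(Q)$.

\begin{Defi}\label{d:root}
A subgroup $Q\le S$ is a \emph{root} of $\calf$ if
\begin{enumerate}[\rm(R1) ]
\item $Q\cong C_p^2$ (\emph{type $\calh$}), or $Q$ is extraspecial of order
$p^3$, of exponent $p$ if $p$ is odd and quaternion if $p=2$ (\emph{type
$\calb$});
\item $|Q:Q\cap T|=p$, and for $e\in Q\sminus T$, $u=c_e|_T$ is small and
$Q\cap T\le T_u$;
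\item $A(Q)\le\autf(Q)$; and
\item $Q$ is not $\calf$-conjugate to a subgroup of $T$.
\end{enumerate}
A subgroup $Y\le C_S(Q)$ is \emph{orthogonal} to $Q$ if each element of $A(Q)$
extends to an element of $\autf(QY)$ that is the identity on $Y$.
\end{Defi}

For a root $Q$, set $T_Q=T_u$, $D_Q=D_u$, and $S_Q=T_QQ$. Then
$Q\cap T=T_Q^{(k)}$ and $\Fr(Q)=T_Q^{(k-1)}$, where $k=1$ in type $\calh$ and
$k=2$ in type $\calb$. Fix $r_Q\in T_Q^{(k+1)}\sminus T_Q^{(k)}$. It induces a
transvection on $Q/\Fr(Q)$, and the conjugates of $c_{r_Q}$ generate $A(Q)$.
All elements of $eT_Q$ are $T_Q$-conjugate. Morphisms defined on $QT$ send $Q$
to a root. By (R4) and Lemma \ref{l:toral}(b),
\begin{equation}\label{e:split}
T=T_Q\times D_Q\quad\text{if $Q$ has type $\calh$.}
\end{equation}

\begin{Defi}
A \emph{frame} $(Q_1,\dots,Q_n;J)$ consists of roots $Q_i$ with distinct tori
$T_{Q_i}$, and a subgroup $J\le S$ permuting them transitively, such that for
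each $i$,
\[ Y_i=N_J(Q_i)\cdot\textstyle\prod_{j\ne i}Q_j \]
centralizes $S_{Q_i}$ and is orthogonal to $Q_i$. Set $Q^*=Q_1\cdots Q_n$. A
\emph{frame automorphism} is an automorphism of $Q^*J$ that is the identity on
$J$ and restricts to an element of $A(Q_i)$ on each $Q_i$.
\end{Defi}

\begin{Prop}\label{p:local}
Let $P\le S$ be centric with $T\nleq P$. Let $H<\autf(P)$ contain $\Aut_S(P)$,
and assume $H/\Inn(P)$ is strongly $p$-embedded in $\Out_\calf(P)$. Then
$P=Q^*J$ for some frame, and $\autf(P)\sminus H$ contains a frame automorphism.
\end{Prop}

\begin{proof}
Set $\Gamma=\autf(P)$, $U=P\cap T$, and $R=N_T(P)$. Then $R/U=C_{T/U}(P)\ne1$.
For $r\in R\sminus U$, the automorphism $c_r\in H$ is trivial on $U$ and on
$P/U$, and is not inner since $P$ is centric.

By strong embedding, $N_\Gamma(K)\le H$ for every $p$-subgroup $K\le\Gamma$
with $K\cap H\nleq\Inn(P)$. Taking for $K$ the automorphisms trivial on $U$ and
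$P/U$, we get $N_\Gamma(U)\le H$. Applying it to $K\gen{c_r}$ and then to $K$,
we get:
\begin{equation}\label{e:dagger}
\parbox{.8\textwidth}{a $p$-subgroup $K\le\Gamma$ normalized by $c_r$ and by an
element of $\Gamma\sminus H$ is contained in $\Inn(P)$.}
\end{equation}

\step{Step 1:} Choose $g\in\Gamma\sminus H$ with $|U:U\cap g(U)|$ minimal. This
index is finite since $P^\circ\le U$. Set
\[ U'=g(U),\quad Z=U\cap U',\quad \wh Q=UU',\quad \ol U=U/Z,\quad E=U'/Z. \]
Then $Z\le Z(\wh Q)$ and $V=\wh Q/Z=\ol U\times E\ne1$. For $r\in R\sminus U$,
both $c_r$ and $s=gc_rg^{-1}$ are trivial on $Z$ and on $P/\wh Q$.

Since $c_r\notin gHg^{-1}$, minimality gives $U'\cap c_r(U')=Z$. So the
homomorphism $\lambda_r\colon E\to\ol U$, $x\mapsto[r,x]$, is injective, and
hence bijective. In the same way, commutation with $s$ is an isomorphism
$\ol U\to E$. Taking $r$ with $r^p\in U$, we see that $V$ is elementary
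abelian.

\step{Step 2:} The group $E$ acts on $\ol T=T/Z$, and $C_{\ol T}(E)=\ol U$.
Otherwise $P$ would have a nontrivial fixed point on $C_{\ol T}(E)/\ol U$,
giving $r\in R\sminus U$ with $\lambda_r$ trivial. So $t\mapsto\lambda_t$
embeds $X=C_{T/U}(E)$ as a $P$-submodule of $\Hom(E,\ol U)$, and its nonzero
$P$-fixed elements are isomorphisms.

The torus $\ol T$ is generated by the tori $C_{\ol T}(E')^\circ$ with
$|E:E'|=p$. When such a torus is nontrivial, $E$ has a nontrivial fixed point
on $C_{\ol T}(E')/\ol U$. This is an element of $X$ of rank one with kernel
$E'$. By Lemma \ref{l:diag}, there are bases $e_1,\dots,e_n$ of $E$ and
$u_1,\dots,u_n$ of $\ol U$, permuted transitively by $P$, such that $X$
consists of the diagonal maps. So $R/U$ has order $p$, and we fix $r\in R$ with
$\lambda_r(e_i)=u_i$.

It also follows that $\ol T=\ol T_1\cdots\ol T_n$, where $\ol T_i\ne1$ is a
torus centralized by the $e_j$ for $j\ne i$. Commutation with $e_i$ maps
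$\ol T_i$ onto itself with kernel $\ol T_i\cap\ol U$. The preimage of this
kernel gives elements of $X$ that kill the $e_j$ for $j\ne i$, so
$\ol T_i\cap\ol U=\gen{u_i}$. Hence $\ol T_i$ has rank $p-1$. The product
$\ol T=\ol T_1\times\dots\times\ol T_n$ is direct, since the fixed subgroups
$\gen{u_i}$ are independent.

\step{Step 3:} Set $L=\gen{c_r,s}$, and identify $E$ with $\ol U$ by
$\lambda_r$. Then $c_r$ and $s$ act on $V$ as
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$, where $c$ is a
unit of $\End_P(\ol U)$. This is a local ring with residue field $\F_p$, since
$\ol U$ is a transitive permutation module. We claim that we may assume
$c\in\F_p$.

The kernel $L_1$ of the resulting map $L\to SL_2(\F_p[c])\to SL_2(p)$ is a
$p$-group, so $L_1\le\Inn(P)$ by \eqref{e:dagger}. Its elements thus act on $V$
as matrices $\mathrm{diag}(y,y)$ with $y$ unipotent and $y^2=1$.

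If $p$ is odd, then $y=1$. Choose $b\in\F_p$ such that the trace $2+bc$ of
$h=c_r^bs$ is nilpotent. On $V$ we have $h^4=1$ and $h^2-1$ is invertible, so
$h^2=-1$. By the Cayley--Hamilton theorem, $2+bc=0$.

If $p=2$, then $h=c_rs$ satisfies $h^3=(c^2+1)h+c$ on $V$. Since $h^3\in L_1$,
this gives $c^2=1$ and $h^3=c$. Replace $g$ by $s$, which changes neither $Z$
nor $\wh Q$, and repeat the above. The new $h$ acts as the square of the old
one, so the new $c$ is $1$. This proves the claim.

Thus $L$ normalizes each $V_i=\gen{u_i,e_i}$, and acts on it as
$SL_2(p)=L/L_1$.

\step{Step 4:} Lift each $e_i$ to $U'$. Since $e_i$ centralizes $Z$, Step 2
shows that $c_{e_i}|_T$ is small, that $T_i=[T,e_i]$ maps onto $\ol T_i$, and
that $e_j$ centralizes $T_i$ for $j\ne i$. So the preimages $\wh Q_i$ of the
$V_i$ commute with each other.

Choose $\theta\in L$, of order $2$ if $p$ is odd and of order $3$ if $p=2$.
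Thus $C_V(\theta)=1$. Set $J=C_P(\theta)$ and $Q_i=[\wh Q_i,\theta]$. By coprime
action, $\wh Q_i=ZQ_i$, $P=Q^*J$, and $\wh Q\cap J=Z$. The group $\wh Q_i$ has
commutator subgroup of order at most $p$, and $Q_i/[Q_i,Q_i]\cong V_i$. Since
$\theta$ acts on $Q_i$, (R1) holds. The group $J$ permutes the $Q_i$
transitively.

Now $L$ normalizes $\gen\theta\Inn(P)$. So each element of $L$ conjugates
$\gen\theta$ in the same way as some $c_q$ with $q\in\wh Q$. It therefore
normalizes each $Q_i$, and sends $J$ to $c_q(J)$. Take $e_i\in Q_i$. Then
$[r,e_i]\in Q_i\cap T_i$ lifts $u_i$, and (R2) follows. The groups $S_i=T_iQ_i$
commute with each other.

Write $c_r(J)=c_{tx}(J)$ with $t\in U$ and $x\in U'$. Since $c_r(J)\le JU$, we
have $c_x(J)\le JU\cap JU'=J$. After replacing $r$ by $t^{-1}r$, we thus have
$[r,J]\le U\cap J=Z$.

Let $y\in N_J(Q_i)$. It is trivial on $V_i$ and commutes with $\theta$, so it
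centralizes $Q_i$. Hence it acts on $T_i$ as a power of $e_i$. It fixes the
component of $rZ$ in $\ol T_i$, which $e_i$ does not. So $y$ centralizes $S_i$.
Lift the first component of $rZ$ to $r_1\in T_1$, let $r_i\in T_i$ be its
$J$-conjugates, and replace $r$ by $r_1\cdots r_n$. Now $r$ centralizes $J$.

Choose $\gamma\in s\Aut_{\wh Q}(P)$ normalizing $J$, and set
$\alpha=\gamma c_r\gamma^{-1}$. It is a noninner $p$-element of
$\gamma H\gamma^{-1}$, so $\alpha\notin H$. It is the identity on $J$, lies in
$A(Q_i)$ on each $Q_i$, and does not normalize $\gen{u_i}$. On $Q_iY_i$, the
automorphisms $c_{r_i}$, $\alpha c_{r_i}\alpha^{-1}$, and $c_q$ for $q\in Q_i$
are trivial on $Y_i$, and they induce $A(Q_i)$ on $Q_i$. This proves (R3), and
that $Y_i$ is orthogonal to $Q_i$.

\step{Step 5:} It remains to prove (R4) when the $Q_i$ are abelian. Set
$Y=C_P(Q^*)$, so that $C_P(Y)\le Y$.

We first show that $Y$ is centric. Let $\varphi\colon N_S(Y)\to N_S(Y')$ send
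$Y$ to a fully normalized conjugate. If $C_S(Y')\nleq Y'$, then some
$x\in C_S(Y')\sminus\varphi(P)$ normalizes $\varphi(P)$. So $\Gamma$ contains a
noninner automorphism that is trivial on $Y$ and on $P/Y$. All such
automorphisms lie in a $p$-group normalized by $c_r$ and $\alpha$, which
contradicts \eqref{e:dagger}.

Set $D=C_T(e_1)^\circ$. It contains $P^\circ$ and maps into
$\prod_{j\ne1}\ol T_j$, so $Q_1\cap D=1$. If $Q_1$ is conjugate into $T$, there
is $\psi\in\homf(C_S(Q_1),S)$ with $\psi(Q_1)\le T$. Then $\psi(Y)$ acts on the
torus $T/\psi(D)$ of rank $p-1$ with at least $p^2$ fixed points, and hence
acts trivially. So $C_T(\psi(Y))^\circ\nleq\psi(D)$, while
$\psi(Y)^\circ\le\psi(D)$. This is impossible since $Y$ is centric.
\end{proof}

\begin{Prop}\label{p:gen}
Each morphism of $\calf$ is a composite of restrictions of morphisms defined on
subgroups containing $T$, and of frame automorphisms lying in $\calf$.
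\end{Prop}

\begin{proof}
Let $\calf'$ be the subsystem of all such composites, and assume
$\calf'\ne\calf$. By Proposition \ref{p:facts}(b), there is a morphism not in
$\calf'$ whose domain $P$ has maximal order. Then $T\nleq P$. By Proposition
\ref{p:facts}(a), we may assume that $P$ is fully normalized and that
$H=\Aut_{\calf'}(P)$ is a proper subgroup of $\autf(P)$.

The group $H$ contains every automorphism that extends to a larger subgroup. By
the extension axiom, $P$ is centric, and $H$ contains each $\beta$ for which
$\Aut_S(P)\cap\beta\Aut_S(P)\beta^{-1}>\Inn(P)$. So $H/\Inn(P)$ is strongly
$p$-embedded, and Proposition \ref{p:local} gives a contradiction.
\end{proof}

\begin{Lem}\label{l:exist}
If $e\in S$ is $\calf$-conjugate into $T$ and $u=c_e|_T$ is small, then
$T_u=T_Q$ for some root $Q$.
\end{Lem}

\begin{proof}
By Lemma \ref{l:small}(a), $D_u$ is fully centralized. By Lemma
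\ref{l:toral}(b), $T$ is not strongly closed in $C_\calf(D_u)$. So
$C_\calf(D_u)$ has a root $Q$ by Proposition \ref{p:gen}, and $T_Q=T_u$. By
Lemma \ref{l:toral}(b) again, $Q$ satisfies (R4) in $\calf$.
\end{proof}

\section{Extending automorphisms of roots}\label{s:ext}

\begin{Lem}\label{l:rigid}
Let $Q_1,\dots,Q_m$ be roots. If $X\le S$ contains each $Q_i$, each $r_{Q_i}$,
and $D=(\bigcap_iD_{Q_i})^\circ$, then each morphism defined on $X$ extends to
$XT$.
\end{Lem}

\begin{proof}
The hypothesis on $X$ is preserved by morphisms defined on $XT$. By Proposition
\ref{p:gen}, it suffices to show that $X$ is contained in no group $P=Q'^*J$
coming from a frame $(Q'_j;J)$. Assume it is. Set $Q'=Q'_1$, fix
$e'\in Q'\sminus T$, and let $u'$ and $u_i$ be the small elements given by $Q'$
and $Q_i$.

An element of $P$ that normalizes $T_{Q'}$ lies in $Q'Y_1$. Hence
\begin{equation}\label{e:bound}
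[X\cap T,e']\le\Fr(Q').
\end{equation}
In particular $T_{Q'}\nleq D$. By Lemma \ref{l:small}(b), one of the following
holds for some $i$.

\step{Case 1:} $T_{Q'}=T_{Q_i}$. Applying \eqref{e:bound} to $r_{Q_i}$, we see
that $Q_i$ has type $\calh$ and $Q'$ has type $\calb$. Write $Q_i=\gen{z,e}$
with $z\in\Fr(Q')$ and $e=qy$, where $q\in Q'$ and $y\in Y_1$. Then $y$
centralizes $T_{Q'}$ and $D_{Q'}=D_{Q_i}$, so $y\in C$. Some element of $A(Q')$
sends $q$ into $T$. Its extension to $Q'Y_1$ sends $Q_i$ into $C$. Each element
of $Q_i$ is conjugate into $T$ by (R3), so this image lies in $T$ by Lemma
\ref{l:toral}(a). This contradicts (R4).

\step{Case 2:} $p=2$ and $\gen{u_i,u'}$ is dihedral of order $8$. Then
$u'(T_{Q_i})\le D_{Q_i}$, so $C_{T_{Q_i}}(u')\le T_{Q_i}\cap D_{Q_i}$. This
group is trivial in type $\calh$ by \eqref{e:split}, and has order at most $2$
in type $\calb$. Since $r_{Q_i}$ has order $4$ or $8$, respectively,
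$[r_{Q_i},e']$ has order at least $4$. This contradicts \eqref{e:bound}.
\end{proof}

\begin{Lem}\label{l:CQ}
Each root $Q$ has a largest orthogonal subgroup $C_Q$, and the following hold.
\begin{enuma}
\item $C_Q$ centralizes $S_Q$ and contains $D_Q$. Also $Q\cap C_Q=\Fr(Q)$ and
$C_S(Q)\le QC_Q$. In type $\calb$, $C_Q=C_S(Q)$.
\item If $Y\le C_S(Q)$, $\varphi\in\homf(QY,S)$, and $\varphi(Q)$ is a root,
then $\varphi(Y\cap C_Q)=\varphi(Y)\cap C_{\varphi(Q)}$.
\end{enuma}
\end{Lem}

\begin{proof}
Point (b) follows once $C_Q$ exists. By Lemma \ref{l:rigid}, morphisms defined
on $N_S(Q)$ extend over $T$. So we may assume that $Q$ is fully normalized.

Set $X=QC_S(Q)$, $r=r_Q$, and $\Gamma=N_{\autf(X)}(Q)$. Elements of $C_S(Q)$
act on $T_Q$ as elements of $Q$ do, so $X=QC_S(S_Q)$, and $c_r$ is trivial on
$X/Q$. Let $L\trianglelefteq\Gamma$ be generated by the conjugates of $c_r$. It
is trivial on $X/Q$. By the extension axiom it induces $A(Q)$ on $Q$.

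In type $\calb$, $C_S(Q)$ fixes $T_Q^{(2)}$ and hence centralizes $T_Q$. So
$c_r$ and all of $L$ are trivial on $C_S(Q)$, and we are done.

In type $\calh$, choose $\theta\in L$ of order $2$ if $p$ is odd and of order
$3$ if $p=2$. Then $X=Q\times C_Q$, where we set $C_Q=C_X(\theta)$. The group
$C_L(Q)$ is a normal $p$-subgroup of $\Gamma$, so it lies in $\Aut_S(X)$, and
hence in $\Inn(X)$. It thus normalizes $C_Q$, and being trivial on $X/Q$, it is
trivial. So $\gen\theta\trianglelefteq L\cong SL_2(p)$, and $L$ normalizes and
hence centralizes $C_Q$. In particular $C_Q$ centralizes $r$, and therefore
$T_Q$. It contains $D_Q$ since it has finite index in $X$. This proves (a).

For maximality, we first claim that $C_Q$ is strongly closed in $C_\calf(Q)$.
Let $X'=Q\times C'$, with $C'\le C_Q$, be centric and radical in $C_\calf(Q)$,
and let $\beta$ be an automorphism of $X'$ in $C_\calf(Q)$. Then
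$[\beta,\theta]$ is trivial on $Q$ and on $X'/Q$. It is therefore inner, and so
trivial as above. Thus $\beta$ normalizes $C'=C_{X'}(\theta)$, and the claim
follows from Proposition \ref{p:facts}(b).

Now let $Y$ be orthogonal to $Q$, and let $\theta'\in\autf(QY)$ extend
$\theta|_Q$ and be trivial on $Y$. Then $\theta'\theta^{-1}$ lies in
$C_\calf(Q)$. So $\theta'$ normalizes, and hence centralizes, $QY\cap C_Q$.
This group is then $C_{QY}(\theta')$, which contains $Y$.
\end{proof}

\begin{Prop}\label{p:frame}
Every frame automorphism lies in $\calf$.
\end{Prop}

\begin{proof}
Fix a frame $(Q_i;J)$. By Lemmas \ref{l:rigid} and \ref{l:CQ}(b), we may assume
that $Q^*$ is fully normalized. We may also enlarge $J$ to contain
$C^*=\bigcap_iC_{Q_i}$. By orthogonality, $\prod_iA(Q_i)\le\autf(Q^*)$. Let
$\Delta\cong A(Q_1)$ be the subgroup of this product that centralizes
$\Aut_J(Q^*)$. It suffices to extend each element of $\Delta$ to an
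$\calf$-automorphism of $X=Q^*J$ that is trivial on $J$.

By Lemma \ref{l:CQ}(a), $C_S(Q^*)\le Q^*C^*\le X$ and $Q^*\cap J=\Fr(Q^*)$.
Also, $Q^*/\Fr(Q^*)$ is the direct sum of the groups $V_i=Q_i/\Fr(Q_i)$. By the
extension axiom, each $\delta\in\Delta$ extends to some $\gamma\in\autf(X)$. By
Lemma \ref{l:CQ}(b), $\gamma$ normalizes $Y_1=N_X(Q_1)\cap C_{Q_1}$.

So $J$ and $\gamma(J)$ give two complements to $\bigoplus_iV_i$ in
$X/\Fr(Q^*)$ whose stabilizers of $V_1$ agree modulo $\bigoplus_{j\ne1}V_j$. By
Shapiro's lemma they are conjugate under $Q^*$. After composing $\gamma$ with
an element of $\Aut_{Q^*}(X)$, we may assume $\gamma(J)=J$.

Let $r$ be the product of the $n$ distinct $J$-conjugates of $r_{Q_1}$. Then
$r$ centralizes $J$, and so $\gamma c_r\gamma^{-1}$ is trivial on $J$. As
$\delta$ varies, these automorphisms induce all transvections conjugate to
$c_r$ on $V_1$, and so generate $SL_2(p)$ there. The elements of $\Delta$ that
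are trivial on $V_1$ are induced by products of the $J$-conjugates of elements
of $Q_1$, and these too centralize $J$.
\end{proof}

Together, Propositions \ref{p:gen} and \ref{p:frame} and Lemma \ref{l:CQ} give
our first main result.

\begin{Th}\label{ThA}
Let $\calf$ be a saturated fusion system over an infinite discrete $p$-toral
group with identity component $T$. Then $\calf$ contains all frame
automorphisms, and is generated by them together with $N_\calf(T)$. In
particular, $\calf$ is determined by $N_\calf(T)$, its roots $Q$, and the
subgroups $C_Q$.
\end{Th}

\section{The subgroup of the Weyl group generated by roots}\label{s:weyl}

\begin{Lem}\label{l:unique}
Let $Q$ be a root. Then
\begin{enuma}
\item $C=T\cdot(C\cap C_Q)$; and
\item each root $Q'$ with $T_{Q'}=T_Q$ is $T_Q$-conjugate to $Q$, so that
$S_{Q'}=S_Q$ and $C_{Q'}=C_Q$.
\end{enuma}
\end{Lem}

\begin{proof}
Fix $e\in Q\sminus T$, and set $D=D_Q$ and $C_1=C\cap C_Q$. We first claim:
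\emph{if $y\in C_1$, and a morphism trivial on $D$ sends $ey$ into $T_Q$, then
$y\in T_Q$.} Indeed, some automorphism trivial on $C_Q$ sends $ey$ to $ty\in C$,
with $t\in T_Q$. By Lemma \ref{l:toral}(a), $ty$ is the image of an element of
$T_Q$ under $C_W(D)$. So $ty\in T_Q$ by Lemma \ref{l:small}(a).

\step{(a)} Assume $TC_1<C$. Then $\gen e$ fixes a coset $cTC_1\ne TC_1$, so
$c^{-1}ec\in eTC_1=eT_QC_1$. After multiplying $c$ by an element of $T_Q$, we
have $c^{-1}ec=ey$ with $y\in C_1$. By the claim, $y\in T_Q$. After adjusting
$c$ again, it centralizes $e$. Then $c\in C\cap QC_Q\le TC_1$, a contradiction.

\step{(b)} Choose $e'\in Q'\cap eC$. By (a), after conjugating by $T_Q$ we have
$e'=ey$ with $y\in C_1$. By the claim, $S_{Q'}=S_Q$. If $p=2$, this group is
dihedral or quaternion according to the type. If $p$ is odd, then by (R4) a
root of type $\calh$ cannot lie in one of type $\calb$. So the types agree, and
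(b) follows.
\end{proof}

\begin{Lem}\label{l:w}
Assume $p$ is odd. Let $Q$ be a root with small element $u$, and let $z$
generate $T_Q^{(1)}$. For each primitive root $a$ modulo $p$, there is
$\wh w\in\autf(TQC_Q)$ of order $p-1$ that normalizes $S_Q$, is trivial on
$C_Q$, and whose restriction $w$ to $T$ satisfies
\[ wuw^{-1}=u^a,\qquad w(z)=z\ \text{ in type }\calb,\qquad
w(z)=z^{1/a}\ \text{ in type }\calh. \]
The Frobenius group $K_Q=\gen{u,w}$ is determined inside $W$ by $\gen u$ and
the type, and $C_T(K_Q)=T\cap C_Q$.
\end{Lem}

\begin{proof}
By Lemma \ref{l:rigid}, we may assume $Q$ is fully normalized, so that $X=QC_Q$
is centric. Choose $h\in A(Q)$ of order $p-1$ that normalizes $Q\cap T$ and
raises $Q/(Q\cap T)$ to the power $a$. Extend it trivially over $C_Q$. It
normalizes $\Aut_{Q\gen{r_Q}}(X)$, so it extends to $X\gen{r_Q}$, and then to
$XT$ by Lemma \ref{l:rigid}. Take for $\wh w$ the $p'$-part of the extension.

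An element of $W$ that commutes with $u$ and fixes $z$ and $D_Q$ acts on $T_Q$
as a root of unity congruent to $1$ modulo $1-\zeta$. It thus lies in $\gen u$.
So $\wh w$ has order $p-1$, and $K_Q$ is unique. The last statement holds since
$C_T(u)=\gen zD_Q$.
\end{proof}

Let $\wt K_Q\le\autf(C)$ be generated by $\Aut_Q(C)$ and, if $p$ is odd,
$\wh w|_C$. It is trivial on $C\cap C_Q$, and hence on $C/T$. When $p=2$, set
$K_Q=\gen u$. By the extension axiom, $\autf(C)$ maps onto $W$.

\begin{Not}\label{n:K}
Let $\calk$ be the set of $W$-conjugates of the groups $K_Q$, and set
$W_0=\gen\calk$. For $K=\gamma K_Q\gamma^{-1}$ with $\gamma\in\autf(C)$, give
$K$ the type of $Q$, and set
\[ T_K=\gamma(T_Q),\qquad D_K=\gamma(D_Q),\qquad C(K)=\gamma(C\cap C_Q). \]
Finally, set $\wh C=\bigcap_{K\in\calk}C(K)$, an intersection taken inside $C$,
and $Z_\calf=T\cap\wh C$.
\end{Not}

These are well defined. Assume $\gamma$ carries the small element of $Q$ to
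that of a root $Q'$. Then $\gamma\Aut_Q(C)\gamma^{-1}$ and $\Aut_{Q'}(C)$ agree
modulo the automorphisms trivial on $T$ and on $C/T$. Those form a normal
$p$-subgroup, so they lie in $\Aut_S(C)$. Hence $\gamma$ extends to $CQ$, and
Lemmas \ref{l:CQ}(b) and \ref{l:unique}(b) apply.

\begin{Lem}\label{l:center}
A frame automorphism of $P$ is trivial on $P\cap\wh C$. If $\calf$ is simple,
then $Z_\calf=1$.
\end{Lem}

\begin{proof}
Let $x=qy\in\wh C$, with $q\in Q^*$ and $y\in J$. Then $y$ normalizes each
$Q_i$, so it lies in each $C_{Q_i}$. Hence so does $q$, and $q\in\Fr(Q^*)$ is
fixed. By Theorem \ref{ThA}, $\Omega_1(Z_\calf)$ is strongly closed. By Lemma
\ref{l:toral}(a), the inner fusion system of this finite abelian group is
normal in $\calf$.
\end{proof}

\begin{table}[ht]
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}\hline
p&\text{conditions}&W&\text{centerless $p$-compact group}\\\hline\hline
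\text{odd}&n\ge2p&\Sigma_n&PSU(n)\\\hline
\text{odd}&n\ge2p,\ \ 2\le m\mid(p-1)&G(m,m,n)&X(m,m,n)\\\hline
3&G=F_4,\ E_6,\ E_7,\ E_8&W(G)&G/Z(G)\\\hline
5&&W(E_8)&E_8\\\hline
2&G\text{ a simple compact Lie group}&W(G)&G/Z(G)\\\hline
2&&C_2\times GL_3(2)&DI(4)\\\hline
\end{array} \]
\caption{Here $X(m,m,n)$ is the $p$-compact group whose Weyl group is the
imprimitive reflection group $G(m,m,n)$. For $m=2$ it is $PSO(2n)$.}
\label{tbl:list}
\end{table}

\begin{Prop}\label{p:models}
Assume $Z_\calf=1$. Then $T=T_1\times\dots\times T_l$ and
$W_0=W_1\times\dots\times W_l$, where each $K\in\calk$ lies in one $W_i$, and
$W_i$ acts rationally irreducibly on $T_i$ and trivially on the other factors.

For each $i$ there is a saturated fusion system $\cale_i$ with
self-centralizing identity component $T_i$ and Weyl group $W_i$, whose set
$\calk$ is $\{K\in\calk\mid K\le W_i\}$ with the same types. Either $p$ is odd
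and $|W_i|_p=p$, or $\cale_i$ is the fusion system of a group in Table
\ref{tbl:list}.
\end{Prop}

\begin{proof}
Since $D_K\le C(K)$, we have $C_T(W_0)^\circ\le Z_\calf=1$. Each $K$ is
irreducible on $[M,K]$. So it is nontrivial on exactly one summand in a
decomposition of $M$ into irreducible $W_0$-modules. This gives the $W_i$ and
$T_i$. The group $T_i\cap\prod_{j\ne i}T_j$ lies in every $D_K$, so the product
is direct. Fix $i$, and let $\Lambda_i$ be the lattice of $T_i$. If $p$ is odd,
then $C_{T_i}(W_i)=1$ by Lemma \ref{l:w}.

\step{Case 1:} $p$ is odd and $|W_i|_p=p$. Fix $K\le W_i$ with
$O_p(K)=U$. Set $G=W_i$, $A=T_i$, and $Z_0=C_A(U)\cap[U,A]$, which has order
$p$. Let $G^\vee\le N_G(U)$ be the subgroup acting trivially on $C_A(U)/Z_0$,
and let $\mu\colon G^\vee\to\F_p^\times\times\F_p^\times$ record the actions on
$U$ and on $Z_0$. Set $\Delta_t=\{(a,a^t)\}$, where $t=0$ in type $\calb$ and
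$t=-1$ in type $\calh$.

By \cite[Theorem 5.11]{OR}, there is a simple system over $A\rtimes U$ with
Weyl group $G$ and essential subgroups of the given type, provided that:
\begin{itemize}
\item $\mu(G^\vee)\ge\Delta_t$ and $G=O^{p'}(G)\mu^{-1}(\Delta_t)$;
\item if $A$ has rank at least $p$, then $t=0$ and $\mu(G^\vee)=\Delta_0$; and
\item the only possible nontrivial $G$-invariant subgroup of $C_A(U)$ is $Z_0$,
and $Z_0$ is not $G$-invariant if $t=0$.
\end{itemize}
Its roots have that type by \cite[Lemma 2.5]{OR}.

The first condition holds since $\mu(K)=\Delta_t$ and the conjugates of $K$
generate $G$. By the Green correspondence, $\Lambda_i$ has at most one
nonprojective indecomposable summand over $N_G(U)$. So if $A$ has rank at least
$p$, then $A$ is not the direct product of $[U,A]$ and $C_A(U)^\circ$. Hence
$t=0$ by \eqref{e:split}, and $C_A(U)$ is a torus, on which $G^\vee$ must act
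trivially. This gives the second condition. If $t=-1$, then $C_A(U)=Z_0$. If
$t=0$, then $K$ centralizes $C_A(U)$, so a $G$-invariant subgroup of $C_A(U)$
lies in $C_A(G)=1$. This gives the third.

\step{Case 2:} $p$ is odd and $p^2$ divides $|W_i|$. By Proposition
\ref{p:linear}, $W_i$ is one of the reflection groups in the first four rows of
Table \ref{tbl:list}. Let $\cale_i$ be the fusion system of the connected
$p$-compact group with Weyl group $(W_i,\Lambda_i)$ \cite[Theorem 1.1]{AGMV}.
Since $C_{T_i}(W_i)=1$, this is the centerless group in the table.

For small $u\in W_i$, the pointwise stabilizer of $D_u$ is a parabolic subgroup
of type $A_{p-1}$. These form one conjugacy class, except in $W(F_4)$, where
there are two classes and each generates only $W(D_4)$. So every small element
of $W_i$ lies in a member of $\calk$. The same holds for $\cale_i$ by Lemma
\ref{l:exist} and Proposition \ref{p:facts}(d).

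Also, $u$ lies in a reflection subgroup of type $A_p$ (or $B_3$ in $W(F_4)$),
whose reflection character has $p$-defect zero. So $\Lambda_i$ has a pure free
$\Z_p\gen u$-sublattice of rank $p$, and $T_u\cap D_u\ne1$. By \eqref{e:split},
the type is $\calb$ in both systems.

\step{Case 3:} $p=2$. Then $W_i$ is a reflection group. Each of its reflections
is conjugate to a member of any generating set of reflections, and so generates
a member of $\calk$. For such a reflection $s$, let $b_s$ be a generator of
$\Lambda\cap[M,s]$ in type $\calb$, and twice a generator in type $\calh$. By
\eqref{e:split}, these are the coroots of a $\Z_2$-root datum. The kernel in
$T$ of the corresponding root is $T\cap C(\gen s)$, so the datum has trivial
center.

An irreducible $\Z_2$-root datum is that of a simple compact Lie group or of
$DI(4)$ \cite{DW2}, \cite[Theorem 8.1]{AG}. In the first case we may take the
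group to be centerless. Its root subgroups are isomorphic to $SU(2)$ or to
$SO(3)$, according as $b_s$ is primitive or not, and contain roots of type
$\calb$ or $\calh$, respectively. For $DI(4)$, every reflection comes from a
root by Lemma \ref{l:exist}. The type is $\calb$ by \eqref{e:split}, since no
reflection is trivial on $\Omega_1(T_i)$.
\end{proof}

Note that for $p=2$, type $\calh$ occurs only for the short roots of factors
$SO(2n+1)$, $n\ge1$.

\section{Simple fusion systems}\label{s:simple}

\begin{Prop}\label{p:C=T}
If $\calf$ is simple, then $C=T$.
\end{Prop}

\begin{proof}
By Lemma \ref{l:center}, $Z_\calf=1$, so Proposition \ref{p:models} applies.

\step{Step 1:} We show that $C=T\times\wh C$. Fix a coset $cT\subseteq C$. We
need an element of it that lies in every $C(K)$.

Assume $p=2$. The group $W_0$ is generated by reflections $s_1,\dots,s_d$, where
$d$ is the rank of $T$, and each reflection is conjugate to one of them. The
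map $T\to\prod_jC/C(\gen{s_j})$ has finite kernel, and its target is a torus of
rank $d$. So it is onto, and we can choose $c$ in every $C(\gen{s_j})$. Then $c$
is fixed by lifts of the $s_j$ to $\autf(C)$, and hence lies in every $C(K)$.

Assume $p$ is odd. Let $\wt W_0\le\autf(C)$ be generated by the conjugates of
the $\wt K_Q$. It is trivial on $C/T$. The kernel of $\wt W_0\to W_0$ is a
normal $p$-subgroup of $\autf(C)$ that is trivial on $T$, so it lies in
$\Inn(C)$. It is thus centralized by $\wt W_0$, and embeds in
$\Hom(C/T,C_T(W_0))=1$. So $W_0$ acts on $C$, and $C(K)=C_C(K)$ by Lemma
\ref{l:w}.

The coset $cT$ defines a class in $H^1(W_0;T)$. It restricts to zero on each
$K$ by Lemma \ref{l:unique}(a), and we must show that it is zero. Since
$C_{T_i}(W_i)=1$, it suffices to consider its image in each $H^1(W_i;T_i)$. If
$|W_i|_p=p$, then $K$ contains a Sylow $p$-subgroup and we are done. Otherwise,
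$W_i$ is generated by $\operatorname{rk}(T_i)$ reflections $s_j$ of order $2$. A
cocycle takes $s_j$ into $[T_i,s_j]$, and $T_i\to\prod_j[T_i,s_j]$ is onto since
its kernel is finite. So $H^1(W_i;T_i)=0$.

\step{Step 2:} We show that $\wh C$ is strongly closed in $C_\calf(T)$. Let
$X=T\times\wh X$, with $\wh X\le\wh C$, be centric and radical in $C_\calf(T)$,
and let $\beta$ be an automorphism of $X$ in $C_\calf(T)$. Fix a root $Q$ and
$e\in Q\sminus T$. The commutator $[\beta,c_e]$ is trivial on $T$ and on $X/T$,
so it is inner. It thus normalizes $\wh X$, and is trivial.

Since $X$ is $\calf$-centric, $\beta$ extends to $XQ$. By Lemma
\ref{l:unique}(b), we may assume that the extension normalizes $Q$. So $\beta$
normalizes $X\cap C_Q$ by Lemma \ref{l:CQ}(b). Conjugating by $\autf(C)$, we see
that $\beta$ normalizes each $X\cap C(K)$, and hence $\wh X$. Now apply
Proposition \ref{p:facts}(b).

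\step{Step 3:} Let $\cale$ be the full subcategory of $C_\calf(T)$ on the
subgroups of $\wh C$. By Step 2 it is isomorphic to $C_\calf(T)/T$, and so is
saturated. A morphism defined on a group between $T$ and $C$ is the composite
of a morphism in $C_\calf(T)$ and an element of $\autf(C)$. The group
$\autf(C)$ normalizes $\wh C$ and $\cale$. By Theorem \ref{ThA} and Lemma
\ref{l:center}, $\wh C$ is therefore strongly closed in $\calf$, and $\cale$
satisfies the invariance and Frattini conditions.

Let $N$ be as in Proposition \ref{p:facts}(c). Then $C_N(T)=T\times\wh CH$ for a
$p'$-group $H$, and $\wh CH$ is normal in $N$. Each element of
$\Aut_\cale(\wh C)$ is induced by some $x\in\wh CH$, and
$[x,C_S(\wh C)]\le C_{\wh CH}(\wh C)=Z(\wh C)$. This is the extension condition.
So $\cale$ is normal in $\calf$. Since $\wh C$ is finite, $\wh C=1$.
\end{proof}

One more lemma is needed at the prime $2$. For roots $Q_i$, we abbreviate
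$T_{Q_i}$, $D_{Q_i}$, and $S_{Q_i}$ to $T_{(i)}$, $D_{(i)}$, and $S_{(i)}$.

\begin{Lem}\label{l:twist}
Assume $p=2$ and $C=T$. Let $Q_1,Q_2$ be roots with distinct commuting
reflections $s_1,s_2$, and assume $Q_2\nleq C_{Q_1}$. Then $Q_1$ and $Q_2$ have
the same type, and some member of $\calk$ other than $\gen{s_1},\gen{s_2}$ is
trivial on $D=(D_{(1)}\cap D_{(2)})^\circ$.
\end{Lem}

\begin{proof}
Write $Q_i=\gen{t_i,e_i}$ with $Q_i\cap T=\gen{t_i}$, and set $r_i=r_{Q_i}$. If
$Q_1\le C_{Q_2}$, then a morphism trivial on $Q_1$ sends $e_2$ to
$t_2\in D_{(1)}$, and $Q_2\le C_{Q_1}$ by Lemma \ref{l:CQ}(b). So
$Q_1\nleq C_{Q_2}$.

By Lemma \ref{l:unique}(b), $[S_{(1)},S_{(2)}]\le T_{(1)}\cap T_{(2)}$. This
group has order at most $2$, and is trivial if one root has type $\calh$. By
Lemma \ref{l:CQ}(a), either both roots have type $\calh$ and commute, or both
have type $\calb$ and $[e_1,e_2]$ generates their common center. In both cases
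$e_2t_1\in C_{Q_1}$ and $e_1t_2\in C_{Q_2}$.

So $A(Q_1)$ and $A(Q_2)$ extend to $Y=Q_1Q_2$, and generate a group
$G\le\autf(Y)$. Identify $Y/\Fr(Y)$ with the even subsets of $\{1,\dots,5\}$ by
\[ t_1=\{1,2\},\quad e_1=\{2,5\},\quad t_2=\{3,4\},\quad e_2=\{4,5\}. \]
Then $A(Q_1)$ and $A(Q_2)$ induce the symmetric groups on $\{1,2,5\}$ and
$\{3,4,5\}$. So $G$ induces $\Sigma_5$, and $r_1,r_2$ induce $(12),(34)$.

Assume the conclusion fails. After conjugating so that $D$ is fully
centralized, replace $\calf$ by $C_\calf(D)$. Now $T_{(1)}$ and $T_{(2)}$ are the
only tori of roots, and every frame has just one root. By Theorem \ref{ThA},
$N_S(T_{(1)})$ is strongly closed.

Let $G_2$ be a Sylow $2$-subgroup of $G$ containing $c_{r_1}$ and $c_{r_2}$.
Some isomorphism from $Y$ to a fully normalized subgroup $Y'$ carries $G_2$
into $\Aut_S(Y')$. It extends over $r_1$, $r_2$, and $D$, and hence over $T$ by
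Lemma \ref{l:rigid}. So we may assume $Y=Y'$ and $G_2\le\Aut_S(Y)$. Some element
of $G$ conjugates $c_{r_1r_2}$ to an element of $G_2$ inducing $(13)(24)$. By
the extension axiom, $r_1r_2\in T$ is $\calf$-conjugate to an element that
sends $t_1$ to $t_2$ modulo $\Fr(Y)$. This element does not normalize
$T_{(1)}$, a contradiction.
\end{proof}

When $C=T$, the group $N$ of Proposition \ref{p:facts}(c) is an extension of
$T$ by $W$. Let $N_0$ be the preimage of $W_0$, and set $S_0=S\cap N_0$.

\begin{Prop}\label{p:recog}
Assume $C=T$ and $Z_\calf=1$. Then $N_0$, together with $S_0$, the roots $Q$,
and the subgroups $C_Q\cap S_0$, is determined up to isomorphism by $T$,
$\calk$, and the types.
\end{Prop}

\begin{proof}
By Lemma \ref{l:unique}(b), the $N$-conjugates of the $S_Q$ form an
$N$-equivariant family $(S_K)_{K\in\calk}$. The roots are the subgroups of the
given type, satisfying (R2), of those $S_K$ that lie in $S$. Since Sylow
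$p$-subgroups of $N_0$ are conjugate, the choice of $S_0$ does not matter.

\step{Case 1:} $p$ is odd. Let $\wh K$ be generated by the $p'$-elements in the
preimage of $K$ in $N$. By Lemma \ref{l:w}, $\wh K_Q$ is generated by $S_Q$ and
an element inducing $\wh w$. So $S_K=O_p(\wh K)$ and $C_Q=C_S(\wh K_Q)$. It thus
suffices to prove that $N_0$ splits over $T$.

Set $N_i=\gen{\wh K\mid K\le W_i}$. Groups $\wh K$ from different factors
normalize each other and intersect trivially, so they commute. Hence $N_i\cap T$
is fixed by $W_j$ for $j\ne i$, and equals $T_i$. So $N_0=\prod_iN_i$.

If $|W_i|_p=p$, then $N_i$ splits by Gasch\"utz's theorem, since $S_K$ splits
over $T_K$. If $W_i$ is $G(m,m,n)$ or $W(F_4)$, it has a normal $p'$-subgroup
with no fixed points on $T_i$, so $H^2(W_i;T_i)=0$.

Otherwise $W_i$ is a simply laced Coxeter group. We give a direct argument for
this case (compare \cite{An}). For a reflection $s$, set $T_s=[T_i,s]$. The
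involutions lifting $s$ form one coset of $T_s$. Choose such a lift of each
simple reflection. The braid relation for the lifts of $s,s'$ reads
$\wt s\,x=x\,\wt s''$, where $x$ is a word in the lifts and $s''\in\{s,s'\}$.
Both $\wt s$ and $x\wt s''x^{-1}$ are involutions lifting $s$. So the relation
holds modulo $T_s$, and by symmetry modulo $T_s\cap T_{s'}$.

If $s$ and $s'$ commute, this intersection is trivial. If not, then after
exchanging them if necessary, some simple reflection is joined to $s'$ and not
to $s$. It fixes $T_s$ and has no nontrivial fixed point on $T_{s'}$. So again
the intersection is trivial, and $N_i$ splits.

\step{Case 2:} $p=2$. For a reflection $s$, write $S_s=S_{\gen s}$ and
$T_s=[T,s]$, and choose $e_s\in S_s\sminus T$. Then $e_s^2$ is trivial in type
$\calh$, and is the involution $z_s\in T_s$ in type $\calb$. Set
$N_i=\gen{S_s\mid s\in W_i}$. As above, the $N_i$ commute with each other.

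Assume $W_i$ is a Weyl group, and let $s,s'$ be simple reflections. The argument
of Case 1, with the cosets $e_sT_s$, shows that $e_s$ and $e_{s'}$ satisfy the
braid relation modulo $T_s\cap T_{s'}$. If $ss'$ has order $3$ or $6$, an element
of order $3$ has no nontrivial fixed point on $T_sT_{s'}$, so $z_s\ne z_{s'}$. If
$ss'$ has order $4$, then $T_sT_{s'}$ has lattice $\Z_2[\sqrt{-1}]$, with axes
spanned by $1$ and $1+\sqrt{-1}$, and again $z_s\ne z_{s'}$. If $ss'$ has order
$2$, then the pointwise stabilizer in $W_0$ of $(D_s\cap D_{s'})^\circ$ is
$\gen{s,s'}$, so $e_s$ and $e_{s'}$ commute by Lemma \ref{l:twist}.

So the braid relations hold. With the values of the $e_s^2$ and the action on
$T_i$, they give a presentation of $N_i$ in which the $S_s$ are specified. The
same presentation defines the discrete normalizer of a maximal torus in the
corresponding Lie group \cite{Ti}.

We next determine the $C_Q\cap S_0$. In type $\calb$, $C_Q=C_S(Q)$. In type
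$\calh$, $C_Q$ is a complement to $\gen{z_s}$ in $C_S(S_s)$ that is invariant
under fusion, by Lemma \ref{l:CQ}. By transfer, there is an $N$-equivariant
family of retractions $\varepsilon_s\colon C_N(S_s)\to\gen{z_s}$ with
$C_Q=S\cap\ker\varepsilon_s$. By Steinberg's theorem on pointwise stabilizers,
$C_{N_0}(S_s)$ is generated by $z_s$, $D_s$, and the $e_{s'}$ for reflections
$s'\ne s$ commuting with $s$. By Lemma \ref{l:twist},
$\varepsilon_s(e_{s'})=1$ unless $s$ and $s'$ are short reflections in the same
factor $SO(2n+1)$. We claim that $\varepsilon_s(e_{s'})\ne1$ in that case.

Let $s_\pm$ be the two long reflections in the same subsystem of type $B_2$. We
may assume that all four root subgroups lie in $S$. They generate the discrete
torus normalizer of $SO(5)$. There, $e_{s_+}$ and $e_{s_-}$ commute, and
$e_{s_+}e_{s_-}$ is $T$-conjugate to $e_se_{s'}$. By orthogonality,
$e_{s_+}e_{s_-}$ is $\calf$-conjugate to a product of elements of order $4$ in
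$T_{s_+}$ and $T_{s_-}$, and such a product is $z_s$ or $z_{s'}$. If
$\varepsilon_s(e_{s'})=1$, then $e_se_{s'}$ is also conjugate to $z_se_{s'}$, and
hence to $z_sz_{s'}$. By Lemma \ref{l:toral}(a), $z_sz_{s'}$ is then
$W$-conjugate to $z_s$ or $z_{s'}$. This is impossible, since $W$ permutes the
involutions of the roots of type $\calh$, and these are linearly independent.
So the $\varepsilon_s$ are determined on $N_0$.

It also follows that $N_i\cap T\le C(K)$ for all $K\nleq W_i$. So
$N_i\cap T=T_i$ for every $i$, and $N_0=\prod_iN_i$.

It remains to treat $W_i=\gen{-1}\times GL_3(2)$. Here $\Omega_1(T_i)$ is the
natural module, and $s$ acts on it as a transvection with center $z_s$. The
stabilizer $W'$ of an involution is a reflection subgroup of type $B_3$ and
index $7$. Its two commuting simple reflections have different centers. So the
above presentation determines the preimage of $W'$, and hence determines the
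class of $N_i$ in $H^2(W_i;T_i)$.

Two equivariant families $(S_s)$ in $N_i$ differ by an element of $T_i/T_s$
fixed by $C_{W_i}(s)$. This group contains $-1$ and acts nontrivially on
$\Omega_1(T_i)/\gen{z_s}$, so there are at most two families. Now
$H^1(W_i;T_i)\cong H^1(GL_3(2);\F_2^3)\ne0$. A nonzero class gives an
automorphism of $N_i$ that is trivial on $T_i$ and $W_i$ but is not induced by
$T_i$. It cannot normalize every $S_s$, since $T_i\to\prod_jT_{s_j}$,
$t\mapsto([t,s_j])_j$, is onto for three generating reflections $s_j$. So it
exchanges the two families, and $(N_i,(S_s))$ is unique up to isomorphism.
\end{proof}

\begin{Th}\label{ThB}
Fix a prime $p$.
\begin{enuma}
\item Let $\calf$ be a simple fusion system over an infinite discrete $p$-toral
group $S$ with identity component $T$. Then $C_S(T)=T$, and exactly one of the
following holds.
\begin{enumerate}[\rm(i) ]
\item $p$ is odd, $|S/T|=p$, and $\calf$ is one of the systems listed in
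\cite[Theorems 5.12 and B]{OR}.
\item $\calf$ is isomorphic to the fusion system of one of the $p$-compact
groups in Table \ref{tbl:list}.
\end{enumerate}
\item Conversely, all of these fusion systems are simple.
\end{enuma}
\end{Th}

\begin{proof}
\textbf{(a) } By Lemma \ref{l:center} and Proposition \ref{p:C=T},
$Z_\calf=1$ and $C=T$. Let $\cale=\cale_1\times\dots\times\cale_l$ be the
product of the systems in Proposition \ref{p:models}. Its roots are those of
its factors. By Proposition \ref{p:recog}, we can regard $\cale$ as a system
over $S_0$, with $N_\cale(T)=\calf_{S_0}(N_0)$, with the same roots as $\calf$,
and with orthogonal complements $C_Q\cap S_0$. By Theorem \ref{ThA},
$\cale\le\calf$. We claim that $\cale$ is normal.

Let $\alpha$ be an automorphism of a frame $(Q_i;J)$ of $\calf$. Then
$Q^*J\cap S_0=Q^*(J\cap S_0)$ is $\alpha$-invariant. The restriction of $\alpha$
to it is a product of frame automorphisms of $\cale$, one for each orbit of
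$J\cap S_0$ on the $Q_i$. Also $N=N_N(S_0)N_0$, and $N_N(S_0)$ preserves the data
that generate $\cale$. By Theorem \ref{ThA}, $S_0$ is therefore strongly closed,
and the Frattini condition holds. The invariance condition holds since
$\autf(S_0)=\Aut_N(S_0)$, and the extension condition since
$C_S(S_0)\le T\le S_0$.

So $\calf=\cale$. Each factor of a product is normal in it, so $l=1$. By
Proposition \ref{p:models}, either (ii) holds, or $p$ is odd and $|S/T|=p$, in
which case \cite{OR} applies. For odd $p$, every group in the table has
$|S/T|\ge p^2$.

\step{(b)} The systems in (i) are simple by \cite{OR}. Let $\calf$ be as in (ii).
By Proposition \ref{p:facts}(d) and the description of the roots in the proof
of Proposition \ref{p:models}, we have $C=T$ and $Z_\calf=1$. Also $W$ is
irreducible, and $W=W_0$: for odd $p$, each of the groups in the table is
generated by the Frobenius subgroups of order $p(p-1)$ in its parabolic
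subgroups of type $A_{p-1}$.

Let $\cale$ be a normal subsystem over $S_1\ne1$. Since $Z(S)\le T$, the
$W$-invariant group $S_1\cap T$ is nontrivial. So $S_1\cap T\nleq C_Q$ for some
root $Q$. The group $T/(T\cap C_Q)$ is uniserial under $Q$, with socle
$(T\cap QC_Q)/(T\cap C_Q)$. Hence $S_1$ contains an element of
$QC_Q\sminus C_Q$. Applying $A(Q)$, we find an element of $S_1$ in $eC_Q$, where
$e\in Q\sminus T$. Taking commutators gives $T_Q\le S_1$. So $T\le S_1$ by
irreducibility, and $S_1=S$ by Proposition \ref{p:facts}(d).

Now $\Aut_\cale(P)\trianglelefteq\autf(P)$ for all $P$. Since $A(Q)$ is
generated by conjugates of $c_{r_Q}$, each root of $\calf$ is a root of $\cale$.
By Lemma \ref{l:w}, $\Aut_\cale(T)=W_0=W$. By the extension axiom, each element
of $\autf(S)$ agrees on $T$ with an element of $\Aut_\cale(S)$. The two differ
by an automorphism trivial on $T$ and on $S/T$, which is inner. So
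$\Aut_\cale(S)=\autf(S)$, and $\cale=\calf$ by the Frattini condition.
\end{proof}

\appendix
\section{Two results on representations}

\begin{Lem}\label{l:diag}
Let $P$ be a $p$-group acting on finite $\F_p$-vector spaces $E$ and $U$, and
let $X\le\Hom(E,U)$ be a submodule. Assume that every nonzero element of
$C_X(P)$ is an isomorphism, and that $X$ contains a map of rank one. Then there
are bases $(e_i)$ of $E$ and $(u_i)$ of $U$, permuted transitively and in the
same way by $P$, such that $X$ is the space of all maps $e_i\mapsto a_iu_i$.
\end{Lem}

\begin{proof}
Fix nonzero $P$-invariant elements $e_0\in E$ and $\psi\in U^*$. The $P$-linear
maps $X\to U$ and $X\to E^*$ given by $x\mapsto x(e_0)$ and
$x\mapsto\psi\circ x$ are injective on $C_X(P)$, and hence injective.

Let $x_1,\dots,x_n$ be the orbit of a map of rank one. Write
$x_i=u_i\otimes\chi_i$, where $u_i=x_i(e_0)$ and $\chi_i(e_0)=1$. The scalar
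$\psi(u_i)$ is independent of $i$, so the $\chi_i$ are distinct. The span of the
$x_i$ contains a nonzero fixed element, which is an isomorphism. So the $u_i$
span $U$. Hence $X\to U$ is bijective, and the $x_i$ span $X$.

For $e\in E$, the rule $x(e_0)\mapsto x(e)$ thus defines an endomorphism of $U$,
and it multiplies $u_i$ by $\chi_i(e)$. So the $u_i$ are common eigenvectors
with distinct eigenvalue functions, and are linearly independent. It follows
that the $x_i$ form a basis of $X$ and the $\chi_i$ a basis of $E^*$. Let
$(e_i)$ be the dual basis.
\end{proof}

\begin{Prop}\label{p:linear}
Let $p$ be odd, and let $W$ be a finite irreducible subgroup of
$GL(M)=GL_d(\Q_p)$ with order divisible by $p^2$. Assume $W$ is generated by a
conjugation invariant set $\calk$ of Frobenius groups $K\cong C_p\rtimes C_{p-1}$
with $\dim[M,K]=p-1$. Then $W$ is one of the reflection groups in the first four
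rows of Table \ref{tbl:list}.
\end{Prop}

\begin{proof}
If $p=3$, each $K$ is generated by reflections. By \cite{CE}, $W$ is a Weyl
group of order divisible by $9$. Type $B_n$ is excluded, since there the $K$
generate only $W(D_n)$.

Assume $p\ge5$, and write $K=\gen{u,w}$ with $|u|=p$ and $|w|=p-1$. Then
$d\ge2(p-1)$. Each nontrivial $p$-th root of unity is a simple eigenvalue of
$u$, the other eigenvalues are $1$, and $u$ has trace $d-p$. The $K$-module
$[M,K]$ is absolutely irreducible and occurs once in $M$, so $W$ is absolutely
irreducible. It is irreducible over $\Q_p$ for $\gen u$, and $C_M(u)=C_M(K)$. By
Clifford's theorem, the normal subgroup $W_1$ generated by all the elements $u$
is irreducible over $\Q_p$. Now extend scalars to $\ol\Q_p$.

\step{Case 1:} $W$ is imprimitive. Assume first that $W_1$ fixes all blocks.
Some $w$ moves a block. This block meets $C_M(u)=C_M(K)$ trivially, so it lies
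in $[M,K]$. Then $[M,K]$ is a sum of blocks and is $W_1$-invariant, which is
impossible.

So some $u$ moves a block. By its eigenvalues, the blocks are lines, and $K$
permutes $p$ suitable basis vectors and fixes the others. Let $A$ be the
diagonal subgroup of $W$. For $a\in O_p(A)$, the elements $u$ and $aua^{-1}$ lie
in a $p$-group and are supported on the same $p$ coordinates. By the argument
for Lemma \ref{l:small}(b), they generate the same subgroup, so $a$ commutes
with $u$. Thus $a$ is constant on the support of every such $p$-cycle. In
particular, no $K$ has diagonal $u$.

So $W/A$ is transitive and generated by groups that move $p$ points
transitively. It is therefore primitive, and by Jordan's theorem it is
$\Sigma_d$, since $d\ge p+3$ and $w$ is odd. Also, $O_p(A)$ is scalar and hence
trivial, so $d\ge2p$.

Each $K$ has a conjugate whose support meets that of $K$ in one point. After
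rescaling the basis, the two generate a permutation group of degree $2p-1$,
which is $\Sigma_{2p-1}$ by Jordan's theorem. So $W$ is generated by
reflections that map to transpositions. Hence $W=G(m,m,d)$, with $m\ge2$ by
irreducibility and $m\mid(p-1)$ by \cite{CE}.

\step{Case 2:} $W$ is primitive. Assume $u=u_1\otimes u_2$, with both factors of
dimension at least $2$. Since $u$ has only one repeated eigenvalue and also has
simple ones, neither $u_i$ has a repeated eigenvalue. So the multiplicity
$d-p+1\ge d/2$ of $1$ is at most the smaller of the two dimensions. This forces
$d=4$, which is impossible. Hence every noncentral normal subgroup of $W$ is
irreducible. Also, $u$ cannot permute tensor factors nontrivially, since it
would then have several repeated eigenvalues.

Assume $W$ has a noncentral normal $\ell$-subgroup, and let $H$ be a minimal
one. Then $\ell\ne p$ since $Z(W)\le\Q_p^\times$, and $|H/Z(H)|=d^2$. The trace
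of $u$ on $\End(M)$ is $(d-p)^2=|C_{H/Z(H)}(u)|$. So $d$ and $d-p$ are both
powers of $\ell$, and $d=p+1<2(p-1)$, a contradiction.

So $W$ has a unique component $E$, which is irreducible, and $W/Z(W)$ is almost
simple with socle $L=E/Z(E)$. If $\gen{L,u}$ is generated by $\alpha$ conjugates
of $u$, then, as in \cite[Lemma 2.1]{DPZ1},
\begin{equation}\label{e:alpha}
2(p-1)\le d\le\alpha(p-1).
\end{equation}
By \cite{GS}, we can take $\alpha\le m/2$ for $A_m$ with $m\ge7$, $\alpha\le m$
for a classical group with natural module of dimension $m$, and
$\alpha\le\ell+3$ for an exceptional group of untwisted rank $\ell$. By
\cite[Theorem 3.1]{DPZ1}, we can take $\alpha=2$ for the sporadic groups, except
that $\alpha\le3$ for the Monster.

No sporadic group with order divisible by $p^2$ satisfies \eqref{e:alpha}
\cite{Atlas}.

If $L=A_m$, then $m\ge2p$ and $d\le m(m-2)/4$. The only nontrivial irreducible
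character of $A_m$ of degree less than $m(m-3)/2$ has degree $m-1$, and faithful
characters of $2{\cdot}A_m$ have degree at least $2^{\lfloor(m-2)/2\rfloor}$. By
\eqref{e:alpha}, the latter occur only when $p=5$, $m\in\{10,11\}$, and $d=16$.
There, elements of order $5$ have trace $-4$ or $1$, and not $d-p$. So $M$ is the
deleted permutation module, and $u$ is a $p$-cycle. Write $w=\lambda\sigma$ with
$\lambda$ scalar and $\sigma\in\Sigma_m$. Both $w$ and $\sigma$ fix the vector
given by the support of $u$, so $\lambda=1$. Since $\det w=-1$, we get
$W=\Sigma_m$.

Now let $L$ be of Lie type. Since $u\in[K,K]$ and $p\ge5$, $u$ is
inner-diagonal. The image of $W$ in $\Out(L)$ modulo diagonal automorphisms is
generated by elements of order dividing $p-1$, and so has order prime to $p$. By
its eigenvalues, $u$ is not a $p$-th power. So the group of inner-diagonal
automorphisms of $L$ has noncyclic Sylow $p$-subgroups.

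Assume $L$ has characteristic $p$, and use the lower bounds for $d$ in
\cite{LS}. If $L=PSL_2(p^a)$, then $a\ge2$ and $d\ge(p^a-1)/2>2(p-1)$.
Otherwise the Sylow $p$-subgroups are nonabelian, so $d\ge p(p-1)$ and
$\alpha\ge5$. For classical groups with $m\ge5$ we have
$d\ge(p^{m/2}-1)/2>m(p-1)$. For exceptional groups, $d\ge p(p^2-1)>11(p-1)$. All
of these contradict \eqref{e:alpha}.

Assume $L$ has characteristic different from $p$. Then $L\ne PSL_2(q)$. The
matrix of $u$ is almost cyclic, so the Main Theorem of \cite{DPZ2} applies. It
says that $L$ is linear, unitary, or symplectic in odd characteristic, or else
belongs to a list of seventeen small groups. In that list, only $PSU_3(4)$,
$PSp_4(4)$, $G_2(4)$, and $\Omega_8^+(2)$ have order divisible by the square of
a prime $p\ge5$, and there $p=5$. For the three families, set
$k=\lfloor m/2\rfloor$. The noncyclic Sylow subgroups and
\cite[\S\,2.1]{DPZ2} give the following bounds.
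\[ \renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|}\hline
L&p\text{ at most}&d\text{ at least}&\alpha\text{ at most}\\\hline\hline
PSL_m(q)&\max\bigl(q-1,\frac{q^k-1}{q-1}\bigr)&\frac{q^m-1}{q-1}-2&m\\\hline
PSU_m(q)&\max\bigl(q+1,\frac{q^k+1}{q+1}\bigr)&\frac{q^m-q}{q+1}&m\\\hline
PSp_{2m}(q)&\frac{q^k+1}2&\frac{q^m-1}2&2m\\\hline
\end{array} \]
(The groups for which these degree bounds fail have order not divisible by
$p^2$.) With $p\ge5$, only $PSU_3(4)$ satisfies \eqref{e:alpha}.

For the four remaining groups we use \cite{Atlas}. The group $PSp_4(4)$ has no
nontrivial degree at most $16$. For $PSU_3(4)$ and $G_2(4)$ we get $d=12$, where
elements of order $5$ have trace $2$ or $-3$. For $\Omega_8^+(2)$ we get $d=8$ or
$28$, and in degree $28$ the trace is $3$. So $d=8$ and $E=[W(E_8),W(E_8)]$. Then
$w=\lambda\sigma$ with $\sigma\in W(E_8)$, and $\sigma$ acts on the rational
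subspace $C_M(u)$ as $\lambda^{-1}$. So $\lambda=\pm1$. Since $\det w=-1$, we
conclude that $W=W(E_8)$.
\end{proof}

\begin{thebibliography}{AGMV}

\bibitem[An]{An} K. Andersen, The normalizer splitting conjecture for
$p$-compact groups, Fund. Math. 161 (1999).

\bibitem[AG]{AG} K. Andersen and J. Grodal, The classification of $2$-compact
groups, J. Amer. Math. Soc. 22 (2009).

\bibitem[AGMV]{AGMV} K. Andersen, J. Grodal, J. M\o ller, and A. Viruel, The
classification of $p$-compact groups for $p$ odd, Ann. of Math. 167 (2008).

\bibitem[AKO]{AKO} M. Aschbacher, R. Kessar, and B. Oliver, Fusion systems in
algebra and topology, Cambridge Univ. Press (2011).

\bibitem[Atlas]{Atlas} J. Conway, R. Curtis, S. Norton, R. Parker, and R.
Wilson, Atlas of finite groups, Oxford Univ. Press (1985).

\bibitem[BLO1]{BLO3} C. Broto, R. Levi, and B. Oliver, Discrete models for the
$p$-local homotopy theory of compact Lie groups and $p$-compact groups, Geom.
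Topol. 11 (2007).

\bibitem[BLO2]{BLO6} C. Broto, R. Levi, and B. Oliver, An algebraic model for
finite loop spaces, Algebr. Geom. Topol. 14 (2014).

\bibitem[BLO3]{BLOr} C. Broto, R. Levi, and B. Oliver, Realizability of fusion
systems by discrete groups, arXiv:2409.09703.

\bibitem[CE]{CE} A. Clark and J. Ewing, The realization of polynomial algebras
as cohomology rings, Pacific J. Math. 50 (1974).

\bibitem[COS]{COS} D. Craven, B. Oliver, and J. Semeraro, Reduced fusion
systems over $p$-groups with abelian subgroup of index $p$: II, Adv. Math. 322
(2017).

\bibitem[DPZ1]{DPZ1} L. Di Martino, M. Pellegrini, and A. Zalesski, On
generators and representations of the sporadic simple groups, arXiv:1210.6152.

\bibitem[DPZ2]{DPZ2} L. Di Martino, M. Pellegrini, and A. Zalesski, Almost
cyclic elements in cross-characteristic representations of finite groups of Lie
type, arXiv:1806.07885.

\bibitem[DW1]{DW1} W. Dwyer and C. Wilkerson, Homotopy fixed-point methods for
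Lie groups and finite loop spaces, Ann. of Math. 139 (1994).

\bibitem[DW2]{DW2} W. Dwyer and C. Wilkerson, Normalizers of tori, Geom. Topol.
9 (2005).

\bibitem[Go]{Go} A. Gonz\'alez, Irreducible $p$-local compact groups I. The
structure of $p$-local compact groups of rank $1$, arXiv:1312.5030.

\bibitem[GL]{GL} A. Gonz\'alez and R. Levi, Automorphisms of $p$-local compact
groups, arXiv:1507.05069.

\bibitem[GLR]{GLR} A. Gonz\'alez, T. Lozano, and A. Ruiz, Some new examples of
simple $p$-local compact groups, arXiv:1512.00284.

\bibitem[GS]{GS} R. Guralnick and J. Saxl, Generation of finite almost simple
groups by conjugates, J. Algebra 268 (2003).

\bibitem[LS]{LS} V. Landazuri and G. Seitz, On the minimal degrees of
projective representations of the finite Chevalley groups, J. Algebra 32
(1974).

\bibitem[LL]{LL} R. Levi and A. Libman, Existence and uniqueness of classifying
spaces for fusion systems over discrete $p$-toral groups, J. London Math. Soc.
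91 (2015).

\bibitem[Mo]{Mo} R. Molinier, Control of fixed points over discrete $p$-toral
groups, and existence and uniqueness of linking systems, J. Algebra 499 (2018).

\bibitem[Ol]{Ol} B. Oliver, Simple fusion systems over $p$-groups with abelian
subgroup of index $p$: I, J. Algebra 398 (2014).

\bibitem[OR]{OR} B. Oliver and A. Ruiz, Reduced fusion systems over $p$-groups
with abelian subgroup of index $p$: III, arXiv preprint (2017).

\bibitem[Ti]{Ti} J. Tits, Normalisateurs de tores I. Groupes de Coxeter
\'etendus, J. Algebra 4 (1966).

\end{thebibliography}

\end{document}
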